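\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title[Exact simulation of hypo-elliptic diffusions]{Exact simulation of hypo-elliptic diffusions and of their Greeks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a diffusion satisfying H\"ormander's condition can be sampled without discretization error in finite expected time, given a priori bounds of moderate growth for its coefficients. The same algorithm returns weights which represent the Greeks up to any prescribed order, exactly and for all bounded measurable payoffs. The proof turns the heat kernel of a free nilpotent Lie group into a subsolution of the true forward equation, whose defect is the law of the diffusion at a stopping time. If ordinary differential equations may be solved, Kusuoka's UFG condition suffices. For elliptic and for kinetic equations we give a sampler in closed form whose cost is polynomial in the dimension.
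\end{abstract}

\subjclass[2020]{65C30, 65C05, 60H07, 35H10}
\keywords{Exact simulation, Greeks, cubature formulas, nilpotent Lie groups, H\"ormander's condition}
\maketitle

\section{Introduction}

We consider the Stratonovich equation
\begin{equation}\label{sde}
dY_t^y=\sum_{i=0}^dV_i(Y_t^y)\circ dB_t^i,\qquad Y_0^y=y\in\R^N,
\end{equation}
with smooth vector fields, a $d$-dimensional Brownian motion $B$ and $B^0_t=t$. We assume that solutions do not explode, and we write $P_tf(y)=E(f(Y_t^y))$.

Cubature on Wiener space \cite{LV} approximates $P_Tf(y)$ to any order in the step size. Teichmann \cite{Tei} extended it to the derivatives of $P_Tf$, the Greeks, by calculating a universal weight on a free nilpotent Lie group and using it in the first time step. His aim was the hypo-elliptic case, in which the exact weights of Malliavin calculus are hard to simulate. All these schemes have a bias, and the bounds for it require some regularity of $f$. In this article we remove the bias altogether.

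For a word $I=(i_1,\dots,i_l)$ in the letters $0,\dots,d$ let $\deg I$ be its length with zeros counted twice. For $I\neq\emptyset,(0)$ we call $V_{[I]}=[V_{i_1},[\cdots,V_{i_l}]\cdots]$ a \emph{bracket} of degree $\deg I$. The degree of a product of brackets is the sum of their degrees. We fix $m\geq1$ and $k\geq0$ and use the following form of H\"ormander's condition, in which brackets with the drift count.

\begin{itemize}
\item[(H)] There is a continuous function $K:\R^N\to[1,\infty)$ such that the $V_i$ and their derivatives up to order $m+k+4$ are bounded by $K(x)$ on the unit ball around $x$, and
\[
\sum_{I\neq\emptyset,(0),\ \deg I\leq m}\langle V_{[I]}(x),\xi\rangle^2\geq\frac{|\xi|^2}{K(x)}\qquad\text{for all }x,\xi\in\R^N.
\]
\end{itemize}
Such a function exists as soon as the brackets of degree at most $m$ span $\R^N$ everywhere. We suppose that one is at our disposal.

An \emph{algorithm} is a finite program working with real numbers, which may contain finitely many real constants. The following have unit cost: an arithmetic operation or comparison, an elementary function or integer part, a uniform random number, and the evaluation at one point of $K$ or of one of the derivatives named in (H).

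\begin{theorem}\label{main}
Let $r\geq1$. There are an algorithm and a constant $C$, both depending only on $d,m,k,r$, with the following properties. If (H) holds, then for every $y\in\R^N$ and $T>0$ the algorithm stops almost surely. It returns a sequence $(\tau_j,y_j)_{0\leq j\leq J}$ and, for every product $\mathcal V$ of brackets with $\deg\mathcal V\leq k$, a number $\pi_{\mathcal V}$.
\begin{enumerate}
\item[(i)] The sequence has the law of $(\tau_j,Y^y_{\tau_j})_{0\leq j\leq J}$ for stopping times $0=\tau_0<\dots<\tau_J=T$ of the Brownian filtration, enlarged by independent exponential variables. In particular $y_J$ has exactly the law of $Y_T^y$.
\item[(ii)] For every bounded measurable $f$,
\[
\mathcal VP_Tf(y)=E(f(y_J)\pi_{\mathcal V}),\qquad
\|\pi_{\mathcal V}\|_{L^r}\leq C\,(T^{-1}+K(y)^C)^{\deg\mathcal V/2}.
\]
\item[(iii)] The expected cost is at most
\[
C\Big(1+T\,E\big(\sup_{t\leq T}K(Y_t^y)^C\big)\Big).
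\]
If $K$ is bounded, the cost has a finite moment of order $r$, and the number of evaluations of the vector fields has an exponential tail.
\end{enumerate}
\end{theorem}

The expected cost is finite, for instance, if the $V_i$ have bounded derivatives and $K$ grows polynomially. By (H) every partial derivative of order $l$ at $y$ is a linear combination of products $\mathcal V$ of degree at most $lm$. Thus prices and Greeks of arbitrary bounded payoffs are obtained by plain Monte Carlo averages, with root mean square error $\varepsilon$ at cost $\mathcal O(\varepsilon^{-2})$.

The algorithm follows this recipe.
\begin{itemize}
\item At the current point $x$ choose a maximal step $h$ and form the stochastic Taylor polynomial. This is a map $\Phi$ from a free nilpotent group $G$, with coordinates $(s,z)$, to $\R^N$. Equation \eqref{sde} lifts exactly through $\Phi$.
\item Damp the heat kernel of $G$ slightly and cut off its low values by a convex function. The result $q$ has a \emph{non-negative} defect $\nu$ in the lifted forward equation.
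\item The density $\nu$ for $s<h$ and the density $q$ at $s=h$ form a probability measure. Draw $(s,z)$ from it by rejection, move to $\Phi(s,z)$, advance the clock by $s$, and repeat. Cubature formulas decide each rejection in finite expected time.
\item In the first step calculate the weights from derivatives of the heat kernel.
\end{itemize}

Theorem \ref{ufg} replaces H\"ormander's condition by the UFG condition of \cite{Kus}. There, as in cubature methods, solving an ordinary differential equation counts as one operation, and the number of operations does not depend on $N$. In Section \ref{appl} we treat elliptic and kinetic equations by a sampler in closed form. In the elliptic case it needs $\mathcal O(1+TN^3)$ steps on average.

\begin{remark}[Earlier results]
The exact algorithms of Beskos, Papaspiliopoulos and Roberts \cite{BR,BPR} apply to equations which can be transformed to additive noise and gradient drift. Blanchet and Zhang \cite{BZ} gave an exact algorithm for general elliptic equations, but its expected running time is infinite. Unbiased estimators, which do not produce samples, come from randomized multilevel methods for sufficiently regular payoffs \cite{RG}. For elliptic equations they also come from parametrix expansions with signed weights \cite{BK,AK,HTT}; see \cite{FKL} for weights for derivatives. To our knowledge, exact sampling in finite expected time had not been established for general elliptic equations, and no exact sampler was available under the general H\"ormander condition.
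\end{remark}

\begin{remark}[Borrowed ideas]
Stopping Brownian motion on a level set of its heat kernel belongs to the method of images \cite{Ler} and underlies the walk on moving spheres \cite{DH}. Non-negative mean value formulas built from a corrected parametrix were used for non-degenerate boundary value problems by Ermakov, Nekrutkin and Sipin \cite{ENS}, and Section \ref{elliptic} is close to that work in spirit. The stopping time of Section \ref{stop} is an instance of Rost's embedding \cite{Ros}. We also use lifting in the manner of Rothschild and Stein \cite{RS}, the recombination of Litterer and Lyons \cite{LL}, and the series method of rejection sampling \cite{Dev}. Differentiating only the first step, with a weight calculated on $G$, is the idea of \cite{Tei}.
\end{remark}

\begin{remark}
The constants in Theorem \ref{main} grow quickly with $d$ and $m$, and we do not evaluate them. We claim polynomial dependence on the dimension only for the samplers of Section \ref{appl}.
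\end{remark}

\section{Heat kernels on free nilpotent groups}\label{group}

We need pointwise bounds for one universal heat kernel and a fast way to calculate it. Constants $c,C>0$ change from line to line. They depend only on $d,m,k,r$ and on the parameters of the statement in which they occur; under (H) the dimension $N$ is bounded in terms of $d$ and $m$. We use the following notations.

\begin{enumerate}
\item Put $M=m+k+2$. Let $\mathbb A$ be the algebra generated by $e_0,\dots,e_d$ subject to $e_I:=e_{i_1}\cdots e_{i_l}=0$ for $\deg I>M$. Let $\mathfrak g$ be the Lie algebra generated by the $e_i$, and $G=\exp\mathfrak g\subset\mathbb A$. This is the group $G^M_{d,1}$ of \cite{Tei}.

\item We complete the generators by iterated brackets to a basis $e_0,\dots,e_n$ of $\mathfrak g$. The degree of $e_\alpha$ is $|\alpha|$, so $|0|=2$. The corresponding vector field on $\R^N$ is $V_\alpha$, where $[V,W]=VW-WV$. We put $\mathcal B=\{\alpha\geq1:|\alpha|\leq m\}$ and $Q=\sum_{\alpha\geq1}|\alpha|$.

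\item We identify $g=\exp(se_0+\sum_{\alpha\geq1}z_\alpha e_\alpha)$ with $(s,z)\in\R\times\R^n$ and write
\[
(\Delta_tz)_\alpha=t^{|\alpha|}z_\alpha,\qquad
\|g\|=|s|^{1/2}+\sum_{\alpha\geq1}|z_\alpha|^{1/|\alpha|},\qquad
\zeta=\Delta_{1/\sqrt s}\,z .
\]

\item The left and right invariant vector fields of $e_\alpha$ are $D_\alpha$ and $\widetilde D_\alpha$. They have polynomial coefficients, are homogeneous, and are free of divergence. We have $D_0s=1$ and $D_\alpha s=\widetilde D_\alpha s=0$ for $\alpha\geq1$.

\item For a list $A=(\alpha_1,\dots,\alpha_l)$ in $\{1,\dots,n\}$ we put $|A|=\sum|\alpha_j|$, $D_A=D_{\alpha_1}\cdots D_{\alpha_l}$ and $V_A=V_{\alpha_1}\cdots V_{\alpha_l}$. The products $D_I,V_I$ for words $I$ are defined in the same way.

\item The solution of $dX_t=\sum_{i=0}^dD_i(X_t)\circ dB^i_t$, $X_0=1$, is written $X_t=(t,Z_t)$. Its generator is $\LL_0=D_0+\frac12\sum_{i=1}^dD_i^2$. A star denotes the formal adjoint with respect to $ds\,dz$.
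\end{enumerate}

The components of $Z_1$ belong to the Malliavin space $\mathcal D^\infty$, and the inverse of their covariance matrix has all moments (see the proof of Proposition 1 in \cite{Tei}). Hence for $H\in\mathcal D^\infty$ and every multi-index $\beta$ there is $H_\beta\in\mathcal D^\infty$ with
\[
E(\partial^\beta f(Z_1)H)=E(f(Z_1)H_\beta)\qquad\text{for all }f\in C_b^\infty,
\]
and the measure $E(H;Z_1\in dz)$ has a density in the Schwartz class \cite[Section 2.1]{Nua}. Let $\varphi$ be the density of $Z_1$. Then $Z_s$ has the density
\[
p(s,z)=s^{-Q/2}\varphi(\zeta),\qquad\text{and}\qquad \LL_0^*p=0\quad\text{for }s>0.
\]
If $\mathsf D$ is a product of fields $D_\alpha,\widetilde D_\alpha$ with $\alpha\geq1$, of total degree $j$, then by homogeneity
\begin{equation}\label{homog}
\mathsf Dp(s,z)=s^{-(Q+j)/2}\sum_\beta P_\beta(\zeta)\,\partial^\beta\varphi(\zeta)
\end{equation}
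for finitely many polynomials $P_\beta$.

\begin{lemma}\label{kernel}
For such $\mathsf D$, for $b\geq0$ and for $0<\eta<1$ we have
\[
\|g\|^b\,|\mathsf Dp(g)|\leq Cs^{(b-j-Q)/2}\varphi(\zeta)^{1-\eta}.
\]
\end{lemma}

\begin{proof}
Take $H=1$. Then $|\partial^\beta\varphi(z)|=|E(H_\beta\mid Z_1=z)|\,\varphi(z)$. For every integer $l\geq1$ the measure $E(H_\beta^{2l};Z_1\in dz)$ has a bounded density, so Jensen's inequality gives $|\partial^\beta\varphi|^{2l}\leq C\varphi^{2l-1}$. Every positive power of $\varphi$ decays faster than any polynomial. The claim follows from \eqref{homog} and $\|g\|=\sqrt s\,\|(1,\zeta)\|$.
\end{proof}

\begin{proposition}\label{compute}
For every $\beta$ and $\eta>0$ there is a deterministic algorithm which, given $\zeta\in\R^n$ and $0<\varepsilon<1$, calculates $\partial^\beta\varphi(\zeta)$ up to an error $\varepsilon$ at cost $C\varepsilon^{-\eta}$.
\end{proposition}

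\begin{proof}
Fix an integer $L$, on which the constants may depend. Let $l\geq1$ be an integer and $t=1/l$. We regard $f\in C_b^L(\R^n)$ as a function on $G$ and put $v(g)=E(f(gX_{1-s}))$ for $g=(s,z)$, $0\leq s\leq1$. Multiplication in $G$ is polynomial. So there is an even $b\geq L$ such that the derivatives of order $L$ of $z\mapsto v(s,z)$ and of $z'\mapsto v(g\cdot(t,z'))$ are bounded by $C\|f\|_{C^L}(1+|z|+|z'|)^b$.

Let $\mathcal P$ be the space of polynomials in $z$ of weighted degree at most $Mb$. It contains all polynomials of ordinary degree at most $b$. By Tchakaloff's theorem \cite{BT} there is a finitely supported probability measure with the same integrals on $\mathcal P$ as the law of $Z_1$. Dilating it, we get such a cubature formula for $X_t$.

Start with the unit mass $\mu_0$ at $1\in G$, and obtain $\mu_{j+1}$ from $\mu_j$ by two operations. First multiply on the right by the cubature formula for $X_t$. Then, in each cube of a grid of mesh $\sqrt t$, reduce the support to at most $\dim\mathcal P$ of its points, keeping the weights positive and the integrals on $\mathcal P$ unchanged. Carath\'eodory's elimination does this at bounded cost per removed point, as in \cite{LL}.

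For $P\in\mathcal P$ the function $P(gg')$ belongs to $\mathcal P$ in $z$ and in $z'$ separately. By induction $\mu_j$ integrates $\mathcal P$ like the law of $Z_{jt}$, so its moments of order $b$ are bounded uniformly in $j$ and $l$. By the identity $v(g)=E(v(gX_t))$ and Taylor's formula, each of the two operations changes the integral of $v$ by at most $C\|f\|_{C^L}t^{L/2}$. Therefore
\[
\Big|E(f(Z_1))-\int f\,d\mu_l\Big|\leq C\|f\|_{C^L}\,l^{1-L/2}.
\]
All points are products of at most $l$ elements of a bounded set, so they satisfy $|z|\leq Cl^M$. Each $\mu_j$ thus has at most $Cl^{(M+1)n}$ points. The total cost is $C$ times a power of $l$ whose exponent does not depend on $L$.

Let $\omega$ be a polynomial times a Gaussian, with integral one and vanishing moments of orders $1,\dots,L-1$. Take $f(z)=\partial_\zeta^\beta\big(l^{n/4}\omega(l^{1/4}(\zeta-z))\big)$. Then
\[
|E(f(Z_1))-\partial^\beta\varphi(\zeta)|\leq Cl^{-L/4},\qquad
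\|f\|_{C^L}\leq Cl^{(n+|\beta|+L)/4}.
\]
The total error is at most $Cl^{1+(n+|\beta|-L)/4}$, and it remains to choose $L$ large.
\end{proof}

Approximate values suffice for exact random decisions.

\begin{lemma}\label{round}
Let $\xi=\Psi((\partial^\beta\varphi(\zeta))_\beta)$, with finitely many fixed $\beta$, a random point $\zeta$ and a random function $\Psi$ which can be evaluated at bounded cost. Suppose we know a Lipschitz constant $L\geq1$ of $\Psi$, valid within distance one of its true argument, with $E(L^c)\leq C$. Let $u$ be uniform on $[0,1]$ and independent of these data. Then $\lfloor\xi+u\rfloor$ has conditional mean $\xi$, and it can be determined at a cost whose $r$-th moment is at most $C$.
\end{lemma}

\begin{proof}
The conditional mean is immediate. In round $j$ we calculate $\xi$ up to $2^{-j}$, at cost $C(2^jL)^\eta$. A further round is needed only if $\xi+u$ lies within $2^{1-j}$ of an integer, which has conditional probability at most $2^{2-j}$. The $L^r$-norm of the cost is therefore at most $C\|L^\eta\|_{L^r}\sum_j2^{j\eta-j/r}$. This is bounded if $\eta r<\min(1,c)$.
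\end{proof}

For $0\leq\xi\leq1$ we can in particular decide whether $u\leq\xi$, by applying the lemma to $1-u$.

\section{Stopping times with explicit laws}\label{stop}

Let $F$ be the function with $F=0$ on $(-\infty,1]$ and
\[
F''(w)=30(w-1)^2(2-w)^2\,1_{[1,2]}(w).
\]
It is convex and of class $C^3$, and $F'''$ is Lipschitz. We have $F(w)=w-\frac32$ for $w\geq2$, and for $w\geq0$
\begin{equation}\label{F}
0\leq F'\leq1,\quad 0\leq F''\leq2,\quad 0\leq wF'-F\leq\tfrac32,\quad w-2\sqrt w\leq F\leq w .
\end{equation}

In this section $W_0,\dots,W_d$ are any smooth vector fields on an open set $U\subset\R\times\R^n$ with $W_0s=1$ and $W_is=0$ for $i\geq1$. We put
\[
\LL=W_0+\frac12\sum_{i=1}^dW_i^2,\qquad \Gamma(v)=\sum_{i=1}^d(W_iv)^2 .
\]
Let $\Xi$ solve $d\Xi_t=\sum_{i=0}^dW_i(\Xi_t)\circ dB_t^i$, starting at $o=(0,z_0)\in U$. Let $p$ be any smooth function on $(0,h]\times\R^n$ such that each $p(s,\cdot)$ is a probability density. Given smooth functions $\Lambda\geq0$ and $\delta>0$ of $s\in(0,h]$, we define
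\[
w=\frac{e^{-\Lambda}p}{\delta},\qquad q=\delta F(w),\qquad \Omega=\{w>1\}=\{q>0\},\qquad \nu=\LL^*q .
\]
The operator $\LL^*$ is the sum of $\frac12\sum_{i\geq1}W_i^2$, a vector field with $s$-component $-1$, and multiplication by $\LL^*1$. The chain rule gives $\nu=0$ outside $\Omega$ and, on $\Omega$,
\begin{equation}\label{nu}
\frac\nu\delta=wF'(w)\Big(\Lambda'+\frac{\LL^*p}{p}\Big)
+\big(wF'(w)-F(w)\big)\Big(\frac{\delta'}\delta-\LL^*1\Big)+\frac12F''(w)\Gamma(w).
\end{equation}

\begin{proposition}\label{embed}
Assume the following.
\begin{enumerate}
\item[(a)] $\overline\Omega$ is a compact subset of $U$ and meets $\{s=0\}$ only in $o$.
\item[(b)] $\Lambda(s)$ and $\epsilon(s):=\int\sqrt{\delta(s)p(s,z)}\,dz$ tend to $0$ as $s\to0$.
\item[(c)] On $\Omega$ we have $\LL^*p\geq-\Lambda'p$ and $\LL^*1\leq\delta'/\delta$.
\end{enumerate}
Then
\[
\int\psi\,d\mu=\int_0^h\!\!\int\psi\nu\,dz\,ds+\int(\psi q)(h,z)\,dz
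\]
defines a probability measure $\mu$. There is a stopping time $0<\tau\leq h$, for the Brownian filtration enlarged by an independent exponential variable, such that $\Xi_\tau$ has law $\mu$ and $\Xi_t\in\overline\Omega$ for $t\leq\tau$. Moreover $P(\tau=h)\geq e^{-\Lambda(h)}-2\epsilon(h)$.
\end{proposition}

\begin{proof}
By (c) and \eqref{F} all three terms in \eqref{nu} are non-negative. By \eqref{F},
\[
e^{-\Lambda(s)}-2\epsilon(s)\leq\int q(s,z)\,dz\leq1 .
\]
With (a) and (b) it follows that $q(s,\cdot)$ tends weakly to the unit mass at $z_0$. For smooth $\psi$, and for $v\in C^2$ vanishing outside $\Omega$, integration by parts gives
\begin{equation}\label{green}
\int(\psi v)(t,z)\,dz=\int(\psi v)(h,z)\,dz+\int_t^h\!\!\int(\psi\,\LL^*v-v\,\LL\psi)\,dz\,ds .
\end{equation}
Take $v=q$ and let $t\to0$. The choice $\psi=1$ shows that $\mu$ is a probability measure, and then in general
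\begin{equation}\label{mean}
\psi(o)=\int\psi\,d\mu-\int_0^h\!\!\int q\,\LL\psi\,dz\,ds .
\end{equation}

We change the $z$-components of the $W_i$ outside a neighbourhood of $\overline\Omega$, so that they become smooth with compact support. Put $\lambda=\nu/q$ on $\Omega\cap\{s<h\}$ and $\lambda=0$ elsewhere. Choose non-negative $\lambda_j\in C_c^\infty$ increasing to $\lambda$. For $f_1,f_2\in C_c^\infty$ the Feynman--Kac formula gives smooth solutions of
\[
\LL\psi_j=\lambda_j\psi_j-f_1,\qquad \psi_j(h,\cdot)=f_2(h,\cdot),
\]
bounded uniformly in $j$. Insert them in \eqref{mean}. The term $\iint(\nu-\lambda_jq)\psi_j$ tends to zero by dominated convergence. With $S_t=\int_0^t\lambda(\Xi_s)\,ds$ we obtain
\begin{equation}\label{fk}
E\Big(\int_0^he^{-S_t}f_1(\Xi_t)\,dt+e^{-S_h}f_2(\Xi_h)\Big)
=\int_0^h\!\!\int f_1q\,dz\,ds+\int(f_2q)(h,z)\,dz .
\end{equation}
This extends to all non-negative measurable $f_1,f_2$.

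For $f_1=\lambda$ and $f_2=1$ the right side of \eqref{fk} is one. The random variable on the left is at most one, with equality only if $S$ does not jump to infinity. So $e^{-S}$ is almost surely continuous. Let $\mathbf e$ be an independent standard exponential variable and put $\tau=h\wedge\inf\{t:S_t\geq\mathbf e\}$. Given $B$, this time has the density $e^{-S_t}\lambda(\Xi_t)$ on $(0,h)$ and the mass $e^{-S_h}$ at $h$. By \eqref{fk} the law of $\Xi_\tau$ is $\mu$, and $P(\tau=h)=\int q(h,z)\,dz$.

Finally, \eqref{fk} shows that $\Xi$ spends no time outside $\overline\Omega$ before $\tau$. By continuity it stays in $\overline\Omega$, so the change of the $W_i$ has no effect.
\end{proof}

\section{Exact simulation of the diffusion}\label{sim}

We return to the group $G$ and its heat kernel $p$. Fix $x\in\R^N$ and write $K=K(x)$. For $g=\sum_Ig_Ie_I\in G$ the stochastic Taylor polynomial is
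\[
\Phi(g)=\sum_{\deg I\leq M}g_I\,(V_I\operatorname{id})(x).
\]

\begin{lemma}\label{lift}
For smooth $f$ and $|A|\leq M$ we have
\begin{equation}\label{jet}
D_A(f\circ\Phi)(1)=V_Af(x).
\end{equation}
On $U=\{\|g\|<cK^{-C}\}$ there are smooth vector fields
\begin{equation}\label{W}
W_i=D_i+\sum_{\alpha\in\mathcal B}\theta_{i\alpha}D_\alpha
\quad\text{with}\quad W_i\Phi=V_i\circ\Phi,\qquad 0\leq i\leq d,
\end{equation}
and for lists $A$ of length at most two
\begin{equation}\label{theta}
|D_A\theta_{i\alpha}(g)|\leq CK^C\|g\|^{M+1-|i|-|A|}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi$ is the restriction of a linear map on $\mathbb A$, we have $D_I\Phi(1)=V_I\operatorname{id}(x)$ for $\deg I\leq M$. The chain rule expresses $D_I(f\circ\Phi)$ through the derivatives of $f$ and the $D_{I'}\Phi$ for subwords $I'$ of $I$. The same formula expresses $V_If$ through the $V_{I'}\operatorname{id}$. Hence $D_I(f\circ\Phi)(1)=V_If(x)$ for $\deg I\leq M$, which implies \eqref{jet}. Taking for $f$ the components of $V_i$, we see that $R_i=V_i\circ\Phi-D_i\Phi$ satisfies
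\begin{equation}\label{vanish}
D_IR_i(1)=0\qquad\text{for }\deg I\leq M-|i| .
\end{equation}

Let $H(g)$ be the matrix with columns $D_\alpha\Phi(g)$, $\alpha\in\mathcal B$. At $g=1$ these are the $V_\alpha(x)$, so $HH^{\top}\geq c/K$ there by (H). For $\|g\|\leq1$,
\begin{equation}\label{near}
|\Phi(g)-x|+|H(g)-H(1)|\leq CK^M\|g\| .
\end{equation}
We can therefore choose $U$ so that $\|g\|<1$, $|\Phi-x|<1$ and $HH^\top\geq c/K$ on $U$. Define
\[
(\theta_{i\alpha})_{\alpha\in\mathcal B}=H^\top(HH^\top)^{-1}R_i .
\]
Then \eqref{W} holds. The derivatives of $\theta_{i\alpha}$ up to order $M+2$ are bounded by $CK^C$, and $\theta_{i\alpha}$ inherits \eqref{vanish} by Leibniz' rule.

Suppose that a smooth function $v$ satisfies $D_Iv(1)=0$ for $\deg I<j$. Then its Taylor series contains no monomial of weighted degree less than $j$. Indeed, a homogeneous polynomial of weighted degree $j'$ which is annihilated by all $D_I$ with $\deg I=j'$ vanishes, by induction on $j'$ and because the $e_i$ generate $\mathfrak g$. Taylor's formula now gives $|v(g)|\leq C\|v\|_{C^j(U)}\|g\|^j$. For $v=D_A\theta_{i\alpha}$ this is \eqref{theta} if the exponent is positive. Otherwise \eqref{theta} follows from boundedness.
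\end{proof}

We apply Section \ref{stop} to these $W_i$, with $o=1$ and
\[
\Lambda(s)=s,\qquad \delta(s)=s^\kappa,\qquad \kappa=r(k+4).
\]
For a list $A=(\alpha_1,\dots,\alpha_l)$ we put $p_A=(-1)^l\widetilde D_{\alpha_1}\cdots\widetilde D_{\alpha_l}p$, so that $p_\emptyset=p$. Left and right invariant fields commute, hence $\LL_0^*p_A=0$ for $s>0$.

\begin{lemma}\label{estimates}
There is a function $h(x)=cK(x)^{-C}\leq1/K(x)$ with the following properties. For $0<h\leq h(x)$ the assumptions of Proposition \ref{embed} hold and $P(\tau=h)\geq\frac12$. On $\Omega$ we have, for $|A|\leq k$ and $1\leq i\leq d$,
\begin{gather}
|p_A|\leq Cs^{-|A|/2-1/4}p,\qquad |W_ip_A|\leq Cs^{-|A|/2-3/4}p,\label{est1}\\
|\LL^*p_A|\leq p/2,\qquad |\LL^*1|\leq1.\label{est2}
\end{gather}
\end{lemma}

\begin{proof}
On $\Omega$ we have $\varphi(\zeta)>s^{\kappa+Q/2}$. Lemma \ref{kernel} with $\eta(\kappa+Q/2)=\frac14$ gives there, for $\mathsf D$ of degree $j$,
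\begin{equation}\label{key}
\|g\|^b\,|\mathsf Dp|\leq Cs^{(b-j)/2-1/4}\,p .
\end{equation}
In particular $\|g\|\leq Cs^{1/4}$ on $\Omega$, which gives (a) for $h\leq cK^{-C}$. The bounds \eqref{est1} follow from \eqref{key}, because $|\theta_{i\alpha}D_\alpha p_A|\leq CK^Cs^{3/4}p\leq p$.

We have $W_i^*v=-D_iv-\sum_\alpha D_\alpha(\theta_{i\alpha}v)$. Expand $\LL^*-\LL_0^*$ by Leibniz' rule. Each term is an operator $D_{A'}$, with $A'$ of length at most two, times one or two factors of the form \eqref{theta}. The resulting exponent of $\|g\|$ exceeds $|A'|$ by $M-1-|\alpha|$ for one factor, and by $2M-|\alpha|-|\alpha'|$ for two, where $\alpha,\alpha'\in\mathcal B$. Both numbers are at least $k+1$. Thus
\[
\LL^*-\LL_0^*=\sum_{A'}b_{A'}D_{A'},\qquad |b_{A'}|\leq CK^C\|g\|^{|A'|+k+1}.
\]
Since $\LL_0^*$ annihilates $p_A$ and $1$, \eqref{key} yields
\[
|\LL^*p_A|\leq CK^Cs^{1/4}p,\qquad |\LL^*1|\leq CK^Cs^{1/4}.
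\]
This proves \eqref{est2} for $h\leq cK^{-C}$, and with it (c). Finally $\epsilon(s)=Cs^{\kappa/2+Q/4}$. This gives (b), and $P(\tau=h)\geq\frac12$ for small $c$.
\end{proof}

\begin{proposition}\label{step}
For $0<h\leq h(x)$ the law of $(\tau,Y^x_\tau)$ is the image of $\mu$ under $(s,z)\mapsto(s,\Phi(s,z))$. The measure $\mu$ can be sampled by rejection, with acceptance probability at least $c$ and at a cost whose $r$-th moment is at most $C$.
\end{proposition}

\begin{proof}
By \eqref{W} and the chain rule, $\Phi(\Xi_t)$ solves \eqref{sde} up to time $\tau$. It therefore equals $Y_t^x$, which proves the first claim.

By \eqref{est1} we have $\Gamma(w)\leq Cs^{-3/2}w^2$ on $\Omega$. Also $s^\kappa\leq p$ there, and $\kappa\geq4$. So \eqref{nu} gives
\[
\nu\leq2p+Cs^{\kappa-2}1_\Omega\leq2p+C\sqrt p\leq Cs^{-Q/2}\sqrt{\varphi(\zeta)} .
\]
Let $\gamma$ be the density of $n$ independent Cauchy variables. There is a constant $C_0$ such that $s^{Q/2}\nu$ and $s^{Q/2}q$ are at most $C_0\gamma(\zeta)$.

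In one trial we put $s=h$ with probability $1/(1+h)$, and otherwise draw $s$ uniformly from $(0,h)$. We draw $\zeta$ from $\gamma$ and $u$ uniformly from $[0,1]$, and put $z=\Delta_{\sqrt s}\,\zeta$. We accept if $(s,z)\in U$ and
\[
u\leq\frac{h^{Q/2}q(h,z)}{C_0\gamma(\zeta)}\quad\text{for }s=h,\qquad
u\leq\frac{s^{Q/2}\nu(s,z)}{C_0\gamma(\zeta)}\quad\text{for }s<h .
\]
The acceptance probability is $1/(C_0(1+h))$, and an accepted point has law $\mu$.

It remains to check that Lemma \ref{round} decides these tests. For $s=h$ the numerator is $\varepsilon F(e^{-h}\varphi(\zeta)/\varepsilon)$ with $\varepsilon=h^{\kappa+Q/2}$. This is $1$-Lipschitz in $\varphi(\zeta)$.

For $s<h$ note that $w/p=e^{-s}s^{-\kappa}$, so \eqref{nu} involves no division by $p$. By \eqref{homog} the quantities $w$, $W_iw$ and $\LL^*p=(\LL^*-\LL_0^*)p$ are linear combinations of values $\partial^\beta\varphi(\zeta)$. Their coefficients, and $\LL^*1$, are calculated exactly from the derivatives of the $V_i$ at $x$ and at $\Phi(s,z)$. Since $K\leq1/s$, these coefficients are bounded by an expression of the form
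\begin{equation}\label{lip}
C\big((1+|\zeta|)/s\big)^C .
\end{equation}
The $\partial^\beta\varphi$ are bounded, so the test has a Lipschitz constant of the same form. As $s$ has density at most one on $(0,h)$, a small power of this constant has bounded expectation on $\{s<h\}$, uniformly in $h$. The number of trials is geometric, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (i) and (iii)]
Put $(\tau_0,y_0)=(0,y)$. As long as $\tau_j<T$, take
\[
x=y_j,\qquad h=\min\{h(y_j),\,T/2,\,T-\tau_j\},
\]
draw $(s,z)$ from $\mu$, and put $(\tau_{j+1},y_{j+1})=(\tau_j+s,\Phi(s,z))$.

On the Brownian side we apply Proposition \ref{step} repeatedly, each time to the shifted Brownian motion and a new exponential variable. All objects depend measurably on $(x,h)$. By the strong Markov property we obtain stopping times for which $(\tau_j,Y^y_{\tau_j})$ is a Markov chain with the same transitions as the algorithm.

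Call a step \emph{complete} if $s=h$. The number $J'$ of complete steps satisfies
\[
J'\leq3+T\sup_{t\leq T}h(Y_t^y)^{-1},
\]
which is finite almost surely. Given the past, each step is complete with probability at least $\frac12$. By the conditional Borel--Cantelli lemma $J<\infty$ almost surely, which proves (i). Summing the conditional probabilities gives
\begin{equation}\label{count}
E(J)\leq2E(J')\leq6+2T\,E\big(\sup_{t\leq T}h(Y_t^y)^{-1}\big).
\end{equation}
The conditional expected cost of a step is at most $C$, so the bound in (iii) follows.

Let $K$ be bounded. Then $J'$ is bounded, and each trial produces a complete step with conditional probability at least $c$. Hence the number of trials has an exponential tail, and so have $J$ and the number of evaluations. The $L^r$-norm of the cost is at most $C\sum_jP(J\geq j)^{1/r}<\infty$. The weights add a cost with bounded $r$-th moment, as we show in the next section.
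\end{proof}

\begin{remark}
Taking $b$ large in \eqref{key} gives $\|g\|\leq C_\eta s^{1/2-\eta}$ on $\Omega$ for every $\eta>0$. Let $K$ be bounded. By \eqref{near}, steps of maximal length $c_\eta\varepsilon^{2+\eta}$ then guarantee $|Y^y_t-Y^y_{\tau_j}|\leq\varepsilon$ on every $[\tau_j,\tau_{j+1}]$. We thus obtain an approximation of the whole path with a prescribed almost sure tolerance, as considered in \cite{BCD}, at expected cost $\mathcal O(\varepsilon^{-2-\eta})$.
\end{remark}

\section{Exact weights for the Greeks}\label{greeks}

We use the objects of the first step, so $x=y$ and $h=\min\{h(y),T/2\}$. The function $\chi(w)=F'(w-1)$ vanishes for $w\leq2$ and equals one for $w\geq3$. For $|A|\leq k$ we define
\[
q_A=\chi(w)p_A,\qquad \nu_A=\LL^*q_A,\qquad
\pi_A=\begin{cases}\nu_A/\nu&\text{for }s<h,\\ q_A/q&\text{for }s=h,\end{cases}
\]
with $\pi_A=0$ where $w\leq2$. By \eqref{nu} and \eqref{est2} the denominators satisfy
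\begin{equation}\label{lower}
\min(\nu,q)\geq\delta w/4\geq\max(p/12,\delta/2)\qquad\text{where }w\geq2 .
\end{equation}

\begin{proposition}\label{weight}
For every bounded measurable $f$,
\[
V_AP_Tf(y)=\int P_{T-s}f(\Phi(s,z))\,\pi_A(s,z)\,d\mu,\qquad
\int|\pi_A|^r\,d\mu\leq Ch^{-r|A|/2}.
\]
\end{proposition}

\begin{proof}
Where $w\leq3$ we have $\varphi(\zeta)\leq9s^\kappa$. Lemma \ref{kernel} with $\eta=\frac14$ and the integrability of $\varphi^{1/4}$ give
\begin{equation}\label{tail}
\int_{\{w\leq3\}}|p_A(s,z)|\,dz\leq Cs^{(\kappa-|A|)/2}.
\end{equation}
The product rule yields
\[
\nu_A=\chi\,\LL^*p_A+\chi'\Big(p_A(\LL^*w-w\LL^*1)+\sum_{i=1}^dW_iw\,W_ip_A\Big)+\frac12\chi''p_A\Gamma(w),
\]
where $\LL^*w=w(1+\kappa/s+\LL^*p/p)$. By Lemma \ref{estimates},
\[
|\nu_A|\leq p+Cs^{-k/2-2}\,p\,1_{\{w\leq3\}} .
\]
Together with \eqref{lower}, and \eqref{tail} for $A=\emptyset$, this gives
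\[
\int_{\{s<h\}}|\pi_A|^rd\mu\leq C\int_0^h\big(1+s^{\kappa/2-r(k+4)/2}\big)ds\leq C .
\]
In particular $\nu_A$ is integrable. At $s=h$, \eqref{lower} and Lemma \ref{kernel} with $\eta=1/(2r)$ give
\[
\int|\pi_A|^rq(h,z)\,dz\leq Ch^{-r|A|/2}\int\sqrt\varphi\,d\zeta .
\]
This proves the moment bound.

The function $(t,x)\mapsto P_tf(x)$ is a smooth solution of the backward equation for $t>0$. Indeed, this is classical for smooth bounded data and truncated vector fields. By H\"ormander's theorem \cite{Hor} the equation is hypo-elliptic under (H), so bounded families of local solutions are relatively compact in $C^\infty$. The property therefore survives the removal of the truncation and bounded pointwise limits in $f$.

Let $\psi\in C_c^\infty(G)$ agree with $P_{T-s}f(\Phi(s,z))$ near $\overline\Omega$. By \eqref{W} we have $\LL\psi=0$ on $\Omega$. As $t\to0$,
\[
\int(\psi p_A)(t,z)\,dz=E\big(\widetilde D_{\alpha_l}\cdots\widetilde D_{\alpha_1}\psi(X_t)\big)
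\to\widetilde D_{\alpha_l}\cdots\widetilde D_{\alpha_1}\psi(1)=D_A\psi(1).
\]
The fields in $D_A$ are tangent to $\{s=0\}$, so the limit equals $V_AP_Tf(y)$ by \eqref{jet}. By \eqref{tail} and $\kappa>k$ the limit is unchanged if we replace $p_A$ by $q_A$. The formula now follows from \eqref{green} with $v=q_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (ii)]
Every $\mathcal V$ is a fixed linear combination of operators $V_A$ with $|A|=\deg\mathcal V$, so it suffices to treat these. With the point $(s,z)$ of the first step and a new uniform variable $u'$, we return
\[
h^{-|A|/2}\big\lfloor h^{|A|/2}\pi_A(s,z)+u'\big\rfloor .
\]
This number has conditional mean $\pi_A$ and differs from it by at most $h^{-|A|/2}$. Given the first step, $f(y_J)$ has mean $P_{T-s}f(\Phi(s,z))$ by the strong Markov property. So (ii) follows from Proposition \ref{weight}.

We check that Lemma \ref{round} applies to $\xi=h^{|A|/2}\pi_A$. The law of the accepted triple $(s,\zeta,u)$ is at most $C$ times the law of a trial. For $s<h$ we may write $\pi_A=\nu_A/\max(\nu,\delta/2)$ by \eqref{lower}, and this has a Lipschitz constant of the form \eqref{lip}. For $s=h$ we have
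\[
\xi=\frac{\chi(w)\,p_A(1,\zeta)}{\varepsilon F(w)},\qquad w=\frac{e^{-h}\varphi(\zeta)}{\varepsilon},\qquad\varepsilon=h^{\kappa+Q/2}.
\]
The denominator is at least $\varphi/12$ where $\chi(w)\neq0$, and $1/\varepsilon\leq9/\varphi$ where $\chi'(w)\neq0$. The acceptance test has certified that $\varphi(\zeta)\geq\varphi_0:=C_0\gamma(\zeta)u$. Replacing the argument $\varphi$ by $\max(\varphi,\varphi_0)$, we get the Lipschitz constant $C(1+|\zeta|)^C\varphi_0^{-2}$. A small power of it has bounded expectation.
\end{proof}

\begin{remark}
After a complete first step with $w\geq3$ we have $\pi_A=p_A/(e^{-h}p-\frac32h^\kappa)$. For a single bracket, $p_A/p$ is, up to the scaling $h^{|A|/2}$, the conditional expectation given $X_h$ of the universal weight of \cite{Tei}. The changed denominator, the cut-off and the incomplete steps together make that asymptotic formula exact.
\end{remark}

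\section{Beyond H\"ormander's condition}

Without H\"ormander's condition, point evaluations do not suffice. Take $V_0(y)=(1,b(y_1))$ on $\R^2$ and no noise, so that the second component of $Y_1^0$ is $\int_0^1b$. If an algorithm stops almost surely for $b=0$, there is a rational interval in $(0,1)$ which it fails to inspect with positive probability. On this event it cannot distinguish $b=0$ from a small bump supported there.

We therefore admit, as cubature methods do, the solution of an ordinary differential equation built from the data as one operation. Vector fields $V_i\in C_b^\infty$ satisfy the \emph{UFG condition} \cite{Kus} if the $C_b^\infty$-module $\mathcal M$ generated by the brackets of degree at most $m$ contains all brackets. The coefficients in these relations are part of the data.

\begin{theorem}\label{ufg}
Under the UFG condition, and with this additional operation, Theorem \ref{main} holds with a constant $K$ and with $f\in C_b^\infty$ in (ii). Apart from $d,m,k$, the constant $K$ depends only on bounds for the operator norms of finitely many derivatives of the data, and not on $N$.
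\end{theorem}

\begin{proof}
For $f\in C_b^\infty$ the function $P_tf$ is smooth. Apart from this, Sections \ref{sim} and \ref{greeks} use (H) only through Lemma \ref{lift}. We prove that lemma for another map $\Phi$. For $g=\exp\ell$ with $\ell=se_0+\sum z_\alpha e_\alpha$ put $V_\ell=sV_0+\sum z_\alpha V_\alpha$, and let $\Phi(g)=e^{V_\ell}(x)$ be given by the flow of $V_\ell$. Taylor's formula gives
\[
f(\Phi(g))=\sum_{\deg I\leq M}g_IV_If(x)+\mathcal O(\|g\|^{M+1}),
\]
and hence \eqref{jet}.

Let $0\leq\alpha\leq n$. In exponential coordinates $D_\alpha(g)$ is the vector $\ell'\in\mathfrak g$ with $\int_0^1e^{-t\operatorname{ad}\ell}\ell'\,dt=e_\alpha$. Its part of degree $j$ is a homogeneous polynomial in $(s,z)$ of weighted degree $j-|\alpha|$. Differentiating the flow gives
\[
D_\alpha\Phi(g)=\int_0^1\big((e^{tV_\ell})_*V_{\ell'}\big)(\Phi(g))\,dt .
\]
Expand the integrand in $t$ to order $M$ with integral remainder, using $\frac d{dt}(e^{tV})_*V'=-(e^{tV})_*[V,V']$. By the definition of $\ell'$ the terms of degree at most $M$ add up to $V_\alpha$. Every other term is a bracket of some degree $j>M$, or an integral of push-forwards of one, times a homogeneous polynomial of weighted degree $j-|\alpha|$.

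All these brackets lie in $\mathcal M$, and $\mathcal M$ is stable under $\operatorname{ad}V_\ell$. So the vectors $((e^{tV_\ell})_*V_{\alpha'})(\Phi(g))$, $\alpha'\in\mathcal B$, solve a linear system of ordinary differential equations in $t$, whose fundamental matrix expresses them through the $V_{\alpha'}(\Phi(g))$. We obtain
\[
V_\alpha\circ\Phi-D_\alpha\Phi=\sum_{\alpha'\in\mathcal B}\rho_{\alpha\alpha'}\,V_{\alpha'}\circ\Phi ,
\]
where $\rho_{\alpha\alpha'}$ vanishes at $g=1$ to weighted order $M+1-|\alpha|$. These functions and their derivatives are found by solving ordinary differential equations. By Gronwall's inequality they are bounded for $\|g\|\leq1$ in terms of the bounds for the data.

For small $\|g\|$ the matrix $1-\rho$, indexed by $\mathcal B$, has a bounded inverse. The identities with $\alpha\in\mathcal B$ then express the $V_{\alpha'}\circ\Phi$ through the $D_\alpha\Phi$. Thus $\theta_{i\alpha}=\sum_{\alpha'}\rho_{i\alpha'}((1-\rho)^{-1})_{\alpha'\alpha}$ satisfies \eqref{W} and \eqref{theta}.
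\end{proof}

\section{Applications}\label{appl}

If the local model of the diffusion is Gaussian, Proposition \ref{embed} applies directly on $\R^N$, and neither lifting nor cubature is needed. In this section $K\geq1$ is a number, and $c,C$ depend only on $K$.

\subsection{Example for $m=1$: elliptic equations}\label{elliptic}
Consider the It\^o equation $dY=b(Y)\,dt+\sigma(Y)\,dB$ with smooth coefficients, and put $a=\sigma\sigma^\top$. Assume that $K^{-1}\leq a\leq K$ and that, for all unit vectors $v,v'$,
\[
|b|,\ |\partial_vb|,\ \|\partial_va\|,\ \|\partial_v\partial_{v'}a\|\leq K,
\]
where $\|\cdot\|$ is the operator norm.

Given $x$, choose $\sigma_0$ with $\sigma_0\sigma_0^\top=a(x)$ and write $z=x+\sqrt s\,\sigma_0\zeta$. Let $p(s,\cdot)$ be the density of $z$ when $\zeta$ is standard normal. It is a constant times $s^{-Q/2}e^{-|\zeta|^2/2}$, with $Q=N$. Put
\[
\Lambda(s)=\tfrac14(s/h)^{1/4},\qquad \rho(s)^2=8(N+7)+(Q+4)\log(h/s),
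\]
and let $\delta(s)$ be the value of $p$ at $|\zeta|=\rho(s)$. Then $\delta'/\delta=2/s$ and $w=e^{-\Lambda+(\rho^2-|\zeta|^2)/2}$. The defect $\nu$ is given by \eqref{nu} with $\Gamma(w)=\langle a\nabla w,\nabla w\rangle$ and
\begin{gather*}
\LL^*1=\tfrac12\sum_{i,j}\partial_i\partial_ja_{ij}-\sum_i\partial_ib_i,\\
\LL^*p=\tfrac12\sum_{i,j}(a_{ij}-a_{ij}(x))\partial_i\partial_jp+\sum_i\Big(\sum_j\partial_ja_{ij}-b_i\Big)\partial_ip+p\,\LL^*1 .
\end{gather*}
One step of the algorithm repeats the following trial until it accepts.
\begin{itemize}
\item With probability $\frac47$ put $s=h$. Otherwise put $s=hu^4$, with $u$ uniform on $[0,1]$.
\item Draw a standard normal $\zeta$. If $s<h$, multiply it by $\sqrt2$ with probability $\frac13$.
\item Accept $(s,z)$ with probability
\[
\frac qp\quad\text{for }s=h,\qquad
\frac{\nu}{\Lambda'p\,\big(2+2^{-N/2}e^{|\zeta|^2/4}\big)}\quad\text{for }s<h .
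\]
\end{itemize}

\begin{theorem}\label{explicit}
With maximal step $h(x)=cN^{-3}$, iteration of this step as in Section \ref{sim} gives an exact sample of $Y_T^y$. The expected number of steps is at most $C(1+TN^3)$. A step takes $7/4$ trials on average, and a trial needs the coefficients and their derivatives at two points and $\mathcal O(N^3)$ further operations.
\end{theorem}

\begin{proof}
Besides $Q\leq2N$ we use only the bounds
\begin{equation}\label{gauss}
|\sigma_0^\top\nabla\log p|\leq\frac{2|\zeta|}{\sqrt s},\quad
\|\sigma_0^\top(\nabla^2\log p)\,\sigma_0\|\leq\frac4s,\quad
|z-x|\leq C\sqrt s\,(1+|\zeta|).
\end{equation}
On $\Omega$ we have $|\zeta|<\rho$, and $N\leq\rho^2\leq64N(1+\log(h/s))$. This gives (a). A Gaussian integral gives $\epsilon(s)=2^{N/2}e^{-\rho^2/4}$, hence (b) and $e^{-\Lambda(h)}-2\epsilon(h)\geq\frac12$.

Let $h\leq cN^{-3}$ with $c$ small. On $\Omega$ we have $\|a(z)-a(x)\|\leq C\rho\sqrt s\leq C\sqrt{Nh}$, so $a(z)\leq2a(x)$. Furthermore $|\LL^*1|\leq CN^2\leq1/s$, and
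\[
\frac{|\LL^*p|}p\leq C\,\frac{\rho(\rho^2+N)+N\rho}{\sqrt s}+CN^2
\leq\frac{C\rho^3}{\sqrt s}\leq\frac{CN^{3/2}}{\sqrt h}\Big(\frac sh\Big)^{-3/4}\leq\Lambda'(s).
\]
So (c) holds and Proposition \ref{embed} applies.

By \eqref{gauss} we have $\Gamma(w)\leq8w^2\rho^2/s$ on $\Omega$. Hence \eqref{F} and \eqref{nu} give there
\[
\nu\leq2\Lambda'p+\big(\tfrac92+32\rho^2\big)\frac\delta s
\leq2\Lambda'p+\frac{33\rho^2}{s}\,e^{(|\zeta|^2-\rho^2)/4}\,p .
\]
Since $\rho^2e^{-\rho^2/8}\leq3$,
\[
33\cdot2^{N/2}\rho^2e^{-\rho^2/4}\leq99\cdot2^{N/2}e^{-N-7}(s/h)^{1/2}\leq\tfrac1{16}(s/h)^{1/4}=s\Lambda' .
\]
Thus $\nu\leq\Lambda'p\,(2+2^{-N/2}e^{|\zeta|^2/4})$, and also $q\leq p$. The two majorants have masses $\frac34$ and $1$, and the trial draws from their normalized sum. So it accepts with probability $\frac47$, and the accepted point has law $\mu$. The iteration is justified as in Section \ref{sim}, and \eqref{count} bounds the number of steps.
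\end{proof}

\subsection{Example for $m=3$: kinetic equations}
Let $Y=(Y',Y'')$ have two components of dimension $N/2$, with
\[
dY'=b(Y)\,dt+\sigma(Y)\,dB,\qquad dY''=Y'\,dt,
\]
where $b$ and $a=\sigma\sigma^\top$ satisfy the bounds of Section \ref{elliptic}. This purely hypo-elliptic class describes a diffusion together with its time integral, as needed for Asian options, and Langevin dynamics with state-dependent noise. For $\zeta=(\zeta',\zeta'')$ we now put
\[
z'=x'+\sqrt s\,\sigma_0\zeta',\qquad
z''=x''+\frac s2(x'+z')+\frac{s^{3/2}}{\sqrt{12}}\,\sigma_0\zeta'' .
\]
For standard normal $\zeta$ the density $p$ of $z$ is the transition density for $b=0$ and $\sigma=\sigma_0$. It has the same form as before, with $Q=2N$.

The formulas for $\Gamma$, $\LL^*1$ and $\LL^*p$ remain valid if all derivatives are taken in $z'$. For these derivatives
\[
\sigma_0^\top\nabla\log p=-\frac{\zeta'-\sqrt3\,\zeta''}{\sqrt s},\qquad
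\sigma_0^\top(\nabla^2\log p)\,\sigma_0=-\frac4s\operatorname{id}.
\]
So \eqref{gauss} holds for $s\leq1/(1+|x'|^2)$. The trial and the proof of Theorem \ref{explicit} therefore apply unchanged, with $h(x)=c/(N^3+|x'|^2)$. By \eqref{count} and Doob's inequality we obtain an exact sample of $Y_T^y$ in an expected number of at most
\[
C\big(1+T(N^3+|y'|^2+NT+T^2)\big)
\]
steps.

\end{document}
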